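# Effective Hamiltonians for interacting electrons in slowly modulated lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive a macroscopic one-body Hamiltonian for interacting lattice fermions near a Dirac point in dimension $d\ge2$. The hoppings are modulated with amplitude $\delta$ on the length scale $1/\delta$. The short-range interaction is weak but stays fixed as $\delta\to0$, so that it is arbitrarily large compared with the energies to be resolved. We prove that the many-body excitation energies, divided by $\delta$, converge with their multiplicities to those of free fermions governed by a Dirac operator with renormalized coefficients. When this operator has a gap, we obtain the asymptotics of the many-body gap, uniformly in the volume, and the dynamics of electron wave packets. As an application, we prove that Kekulé vortices in interacting graphene carry a sharp fractional charge.

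## 1. Introduction

Electrons in a slowly modulated crystal are commonly described by a continuum Hamiltonian. Near a conical band crossing this is a Dirac operator with variable coefficients. The phenomena it predicts, such as domain wall states, vortex modes and fractional charges, occur at energies of the order of the modulation amplitude $\delta$. Electrons also interact, with a strength $\lambda$ that has no reason to decrease with $\delta$. We ask whether a one-body macroscopic model survives the limit $\delta\to0$ at fixed $\lambda$, and which model it is.

Without interactions the theory is well developed; see [6, 16] for wave packets and [1, 5] for resolvent expansions. Bal, Cazeaux, Massatt and Quinn [2, 3] construct effective Hamiltonians of arbitrary order for modulated tight-binding models and justify them dynamically. The spectral comparison of the two descriptions is left open in [2], where it is motivated by the Kekulé vortex of Hou, Chamon and Mudry [11].

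Two kinds of results are available with interactions. The stability theorems [4, 10, 14] allow inhomogeneous systems, but the admissible interaction vanishes with the one-body gap, which is here at most of order $\delta$. Renormalization methods reach fixed $\lambda$. Giuliani and Mastropietro [7] constructed the ground state of the honeycomb Hubbard model, and Giuliani, Mastropietro and Porta [8] allowed a constant mass much smaller than $\lambda$. These works concern correlations and transport in translation invariant systems. We know of no earlier result in this regime that treats a non-constant modulation or identifies the many-body energy levels. Even without modulation, the free Dirac form of the spectrum on a torus has been a prediction supported by numerics [20].

We work with $|\lambda|\le\lambda_0$, where $\lambda_0$ depends neither on $\delta$ nor on the modulation. The paper makes three contributions.

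First, we construct a renormalized Dirac operator $\mathbf H_\lambda$ that determines the whole low-lying spectrum. If $E_n$ are the many-body eigenvalues on a macroscopic torus and $e_k$ are the eigenvalues of $\mathbf H_\lambda$, Theorem 2.5 states that the numbers $(E_n-E_0)/\delta$ converge, with multiplicity, to the finite sums $\sum_{k\in I}|e_k|$. No gap is assumed, so that domain walls and vortices are included.

Second, when $\mathbf H_\lambda$ has a gap $g$ at zero, Theorem 2.6 shows that the ground state is unique and that the many-body gap is $\delta(g+o(1))$, uniformly in the volume. Corollary 2.7 shows that an added electron propagates according to $\mathbf H_\lambda$.

Third, Theorem 3.1 establishes the fractionalization predicted in [11] for interacting electrons. A unit Kekulé vortex carries charge $\pm\frac12$ per flavor, and both the error and the variance vanish as the vortices separate at fixed $\delta$ and $\lambda$.

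The proof adds a mass at low momenta and lowers it in dyadic steps. Regulators of this kind go back to Wetterich [21], and absorbing the self-energy into the propagator is standard [7, 18]. Three further ingredients are specific to our problem.

- The modulation enters as a complex parameter, so that Cauchy estimates isolate its renormalization.
- A step of the iteration needs invertibility only at its two endpoints. We can therefore reverse the sign of the regulator, or exchange it for a mass with vortices, without a gapped interpolation.
- Energy levels are recovered from the partition function, which excludes states invisible to few-particle correlations.

We obtain only the leading order in $\delta$. Strong or long-range interactions, and gapless modulations in infinite volume, are not covered.

**Notation.** The slow variable is $X=\delta x$, and $D_X=-i\nabla_X$. We write $c_p,c_p^*$ for the fermion operators, $n_p=c_p^*c_p$, $c^*(f)=\sum f(p)c_p^*$ and $d\Gamma(h)=\sum h(p,q)c_p^*c_q$. Gibbs expectations at inverse temperature $\beta$ are denoted by $\langle\cdot\rangle$, with $B(\tau)=e^{\tau H}Be^{-\tau H}$ and $\langle B;B'\rangle=\langle BB'\rangle-\langle B\rangle\langle B'\rangle$. Schwinger functions are time-ordered expectations of products of $c_p(\tau)$ and $c^*_q(\tau')$. An unlabelled norm of an operator is the operator norm. Constants in $\lesssim$ do not depend on $\delta$.

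## 2. Macroscopic limit of interacting tight-binding Hamiltonians

Fix $d\ge2$, a number $N$ of orbitals and a range $r_*$. Sites are pairs $p=(x,\alpha)$ with $x\in\Lambda=(\mathbb Z/L\mathbb Z)^d$ and $1\le\alpha\le N$, where $L\gg r_*$.

**Assumption 2.1.** The kernels $h_0$ and $v$ are real, symmetric, translation invariant and of range at most $r_*$. Let $a(\xi)=\sum_uh_0(0,u)e^{iu\cdot\xi}$, let $P\neq0$ be the orthogonal projection onto $\ker a(0)$, and let $Q=I-P$.

1. The matrix $a(\xi)$ is invertible for $\xi\notin2\pi\mathbb Z^d$, and $P(\zeta\cdot\nabla a(0))P$ is invertible on $\operatorname{Ran}P$ for $\zeta\ne0$.
2. There is a diagonal matrix $J$ with entries $\pm1$ such that $Ja=-aJ$.
3. There is a family $\mathcal U$ of signed site permutations $(uf)(x,\alpha)=\epsilon_\alpha f(Ox+t_\alpha,\pi(\alpha))$, with $O$ in a finite subgroup of $GL(d,\mathbb Z)$, that commute with $h_0$ and $J$ and whose underlying permutations preserve $v$. Every matrix $S$ that anticommutes with $J$ and commutes with the action of $\mathcal U$ on constant functions satisfies $S=QSQ$.

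Several Dirac points are folded onto $\xi=0$ by enlarging the cell. By item 1 and a Schur complement, $|a(\xi)^{-1}|\lesssim|\xi|^{-1}$ on $[-\pi,\pi]^d$. Item 3 expresses that the crossing is protected by symmetry. It is verified for graphene in Section 3.

**Assumption 2.2.** Let $\ell=\delta L\ge1$ and $\mathbb T_\ell=(\mathbb R/\ell\mathbb Z)^d$. The modulation $W$ is Hermitian, of range at most $r_*$, and
$$|W(x,x+u)-\delta w_u(\delta x)|\le A\delta^2,$$
where $w_u:\mathbb T_\ell\to\mathbb C^{N\times N}$ satisfies $w_{-u}=w_u^*$ and $\|w_u\|_{W^{1,\infty}}\le A$.

No symmetry is required of $W$. The many-body Hamiltonian is
$$H_\delta=d\Gamma(h_0+W)+\lambda V,\qquad V=\sum_{p\ne q}v(p,q)\big(n_p-\tfrac12\big)\big(n_q-\tfrac12\big).\tag{2.1}$$
Its eigenvalues on the full Fock space, repeated with multiplicity, are $E_0\le E_1\le\cdots$.

### 2.1 Macroscopic model and Schwinger functions

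Appendix C.2 constructs Hermitian matrices $Z,S_0,\dots,S_d$ and a linear map $\mathcal Z$ from families $w=(w_u)$ to matrices, with $\mathcal Zw$ Hermitian when $w_{-u}=w_u^*$. They are analytic in $\lambda$, depend only on $(h_0,v,r_*,\lambda)$, and satisfy
$$S_0=QS_0Q,\qquad |Z-I|+\sum_i|S_i|+|\mathcal Z|\lesssim|\lambda|.\tag{2.2}$$
Set $a_\lambda(\xi)=a(\xi)+S_0+\sum_{i\ge1}S_i\sin\xi_i$, and let $z=PZP$ on $\operatorname{Ran}P$. The effective Hamiltonian is the elliptic self-adjoint operator
$$\mathbf H_\lambda=z^{-1/2}P\Big(\nabla a_\lambda(0)\cdot D_X+\sum_uw_u(X)+\mathcal Zw(X)\Big)Pz^{-1/2}\tag{2.3}$$
on $L^2(\mathbb T_\ell;\operatorname{Ran}P)$. At $\lambda=0$ it is the sector Hamiltonian of [2]. Its lattice counterparts are
$$h^{\rm ren}=a_\lambda(D_x)+W+\delta\,\mathcal Zw(\delta x),\qquad \mathsf h=\delta^{-1}Z^{-1/2}h^{\rm ren}Z^{-1/2}.$$
We compare the lattice with the continuum through the partial isometry $\mathcal I$ that removes the Fourier modes of $f$ outside $\delta^{-1}[-\pi,\pi)^d$ and then samples $\delta^{d/2}f(\delta x)$.

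Let $\omega(\xi)=\sum_{e}(1-\cos e\cdot\xi)$, where $e$ runs over the orbit of the unit vectors under the group of the matrices $O$. For $0<\mu\le1$ define
$$\chi_\mu=e^{-\omega(D_x)/\mu^2},\qquad R_\mu=\mu J\chi_\mu^2.\tag{2.4}$$
Both commute with $\mathcal U$. In this section we take
$$\eta=\frac1{100(d+1)},\qquad \mu\in2^{-\mathbb N}\cap[\delta^{1-\eta},2\delta^{1-\eta}),\qquad M=\mu/\delta.\tag{2.5}$$

For $s\in[0,1]$, let $G_s$ be the two-point Schwinger function of $H_{\delta,s}=H_\delta+s\,d\Gamma(R_\mu)$. We view it as an operator on $\beta$-antiperiodic functions, acting as $\hat G_s(k_0)$ at the frequency $k_0\in(2\mathbb Z+1)\pi/\beta$. It will be compared with
$$\mathcal G_s=(Z\partial_\tau+h^{\rm ren}+sR_\mu)^{-1}.$$
We call $f\in\ell^2$ *macroscopic* if $\|f\|\lesssim1$ and $L^{-d}\sum_\xi|\hat f(\xi)|\lesssim\delta^{d/2}$, where $\hat f(\xi)=\sum_xe^{-i\xi\cdot x}f(x)$.

**Proposition 2.3.** *There is $\lambda_0>0$, depending only on $(h_0,v,r_*)$, with the following property. Let $\lambda\in[-\lambda_0,\lambda_0]$ and consider either of two regimes:*

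- *(T) $\ell$ and $T=\delta\beta$ are fixed, and $s\in[0,1]$;*
- *(G) $s=0$, $\delta\beta\ge1$, and $\operatorname{dist}(0,\operatorname{spec}\mathbf H_\lambda)\ge g'+\varepsilon$, with $g'\ge0$ and $\varepsilon>0$.*

*For small $\delta$, with threshold and constants depending only on $A$ and on $(\ell,T)$, respectively $\varepsilon$, the following hold.*

1. *$\|G_s-\mathcal G_s\|\le\delta^{-1/3}$.*
2. *The connected Schwinger functions of $m\ge4$ fields $c(f)$ or $c^*(f)$, with macroscopic $f$, are bounded by $C_m\delta^{1/2}$.*
3. *In regime (G), monomials $B,B'$ in the $c_p,c_p^*$ of total degree $m$ satisfy*
$$|\langle B(\tau);B'\rangle|\le C_m\delta^{-C_m}e^{-\gamma\tau},\qquad0\le\tau\le\beta/2,\tag{2.6}$$
*with $\gamma=\delta g'$.*

*The bound (2.6) also holds for $H_{\delta,1}$, with $\gamma=c_0\mu$ for a constant $c_0>0$, for every $\beta\ge1/\mu$.*

The proof is in Appendix C. The next lemma is a self-adjoint version of the criterion used in [4].

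**Lemma 2.4.** *If (2.6) holds at fixed $\delta$ and $L$ for all large $\beta$, with $\gamma>0$, then the ground state is unique and the gap is at least $\gamma$.*

*Proof.* As $\beta\to\infty$, the Gibbs state tends to the normalized trace $\operatorname{tr}$ on the ground space. By bilinearity, every operator $B$ satisfies
$$\big|\operatorname{tr}(B^*e^{-\tau(H-E_0)}B)-|\operatorname{tr}B|^2\big|\le C_Be^{-\gamma\tau}.$$
A nonzero traceless $B$ acting within the ground space would violate this bound, so that space is one-dimensional. Choosing $B$ to map the ground state to an excited eigenvector gives the gap. ∎

### 2.2 Convergence of the many-body spectrum

We can now state our main theorem.

**Theorem 2.5.** *Suppose Assumptions 2.1 and 2.2 hold. Fix $\ell$, $w$ and $|\lambda|\le\lambda_0$, and let $\delta=\ell/L$. Let $(e_k)$ be the eigenvalues of $\mathbf H_\lambda$, with multiplicity. Let $0=\mathcal E_0\le\mathcal E_1\le\cdots$ list the sums $\sum_{k\in I}|e_k|$ over all finite sets $I$ of indices. Then*
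$$\lim_{\delta\to0}\frac{E_n-E_0}{\delta}=\mathcal E_n\qquad\text{for every }n\ge0.\tag{2.7}$$

*Proof.* Fix $T>0$, and set $\beta=T/\delta$ and $R=R_\mu$. Let $\varphi(s)=\log\operatorname{Tr}e^{-\beta H_{\delta,s}}$, and let $\varphi_0(s)$ be the same quantity for $d\Gamma(Z^{-1/2}(h^{\rm ren}+sR)Z^{-1/2})$. We apply to both the formula
$$\varphi(0)=\varphi(1)-\varphi'(1)+\int_0^1s\varphi''(s)\,ds.\tag{2.8}$$

*Step 1.* Let $B$ be $H_{\delta,1}$ or $d\Gamma(R)$. The energy commutes with the evolution, so in the Gibbs state of $H_{\delta,1}$,
$$\partial_\beta\langle B\rangle=-\langle H_{\delta,1}(\beta/2);B\rangle=O(\delta^{-C}e^{-c_0\mu\beta/2})$$
by (2.6). Integrate from $\beta$ to $\infty$, and recall that $\mu\beta=MT\ge T\delta^{-\eta}$. This gives $\langle B\rangle=\langle B\rangle_{\beta=\infty}+O(\delta^\infty)$.

By Lemma 2.4 the ground state of $H_{\delta,1}$ is unique. A second integration then gives $\varphi(1)=-\beta\inf\operatorname{spec}H_{\delta,1}+O(\delta^\infty)$. Since $\varphi'(1)=-\beta\langle d\Gamma(R)\rangle$, the quantity $\varphi(1)-\varphi'(1)$ equals $T$ times a number independent of $T$, up to $o(1)$. The same is true of $\varphi_0$, because $h^{\rm ren}+R$ has a gap of order $\mu$ by Lemma B.1.

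*Step 2.* The derivative $\varphi''(s)$ is the truncated two-point function of $d\Gamma(R)$, integrated over both times. It equals $-\sum_{k_0}\operatorname{Tr}(R\hat G_sR\hat G_s)$ plus a connected four-point term. For $\varphi_0''$, the first expression holds with $\mathcal G_s$, and the second term is absent.

Diagonalize $R$ in normalized plane waves, which are macroscopic. Its trace norm is $O(\mu M^d)$. By Proposition 2.3, the four-point term is therefore $O(M^{2d+2}\delta^{1/2})$.

The spectral representation gives $\|\hat G_s(k_0)\|+\|\hat{\mathcal G}_s(k_0)\|\lesssim1/|k_0|$. The two traces thus differ by at most
$$C\|R\|_{\rm HS}^2\sum_{k_0}\frac{\min(\delta^{-1/3},|k_0|^{-1})}{|k_0|}\lesssim M^{d+2}\delta^{2/3}\log(1/\delta).$$
Hence $\varphi''-\varphi_0''\to0$ uniformly in $s$.

*Step 3.* Up to a term linear in $T$, we have $\varphi_0(0)=\operatorname{Tr}\log(1+e^{-T|\mathsf h|})$. By Lemma B.3 this tends to $\sum_k\log(1+e^{-T|e_k|})$. With (2.8), we obtain numbers $b_\delta$, independent of $T$, such that
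$$\sum_ne^{-T(E_n/\delta-b_\delta)}\longrightarrow\prod_k(1+e^{-T|e_k|})=\sum_ne^{-T\mathcal E_n}\qquad(T>0).$$
Weight the eigenvalue counting measures by $e^{-E}$. Their Laplace transforms converge near zero, so the weighted measures converge weakly. The counting functions then converge at every point outside $\{\mathcal E_n\}$. Thus $E_n/\delta-b_\delta\to\mathcal E_n$ for each $n$, which implies (2.7). ∎

### 2.3 Gapped Hamiltonians and wave packets

Let $\mathsf K=(H_\delta-E_0)/\delta$. When the ground state $\Omega$ is unique, define the spectral function $\nu$ by
$$\langle f,\nu(F)f'\rangle=\langle\Omega,c(f)F(\mathsf K)c^*(f')\Omega\rangle+\langle\Omega,c^*(f')F(-\mathsf K)c(f)\Omega\rangle .$$
By the anticommutation relations, $\|\nu(F)\|\le\sup|F|$.

**Theorem 2.6.** *Suppose Assumptions 2.1 and 2.2 hold, and fix $A$ and $g_0>0$. The following statements hold as $\delta\to0$, uniformly in $|\lambda|\le\lambda_0$, $\ell\ge1$ and $W$ such that $g:=\operatorname{dist}(0,\operatorname{spec}\mathbf H_\lambda)\ge g_0$. The ground state of $H_\delta$ is unique,*
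$$E_1-E_0=\delta\,(g+o(1)),\tag{2.9}$$
*and for each $F\in C_0(\mathbb R)$,*
$$\big\|\nu(F)-\mathcal Iz^{-1/2}F(\mathbf H_\lambda)z^{-1/2}\mathcal I^*\big\|\to0.\tag{2.10}$$
*The connected ground state Schwinger functions of $m\ge4$ macroscopic fields are $O(\delta^{1/2})$.*

*Proof.* Uniqueness and the lower bound in (2.9) follow from Lemma 2.4 and Proposition 2.3 with $g'=g-\varepsilon$. The last statement is item 2 of that proposition as $\beta\to\infty$.

For $y\ne0$, let $\beta\to\infty$ along values for which $\delta y$ is an allowed frequency. Then $\delta\hat G_0(\delta y)\to\nu(F_y)$, where $F_y(E)=(iy+E)^{-1}$. Item 1 gives
$$\|\nu(F_y)-Z^{-1/2}F_y(\mathsf h)Z^{-1/2}\|\le\delta^{2/3}.$$
The $F_y$ span a dense subspace of $C_0(\mathbb R)$, since a measure annihilating them has vanishing Cauchy transform. So (2.10) follows from Lemma B.3, uniformly on compact subsets of $C_0(\mathbb R)$.

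Testing $\mathbf H_\lambda$ on a constant function shows that $g\le CA$. Apply (2.10) to a bump of width $\varepsilon$ around the eigenvalue $\pm g$. Then $\nu(F)\ne0$, so $\mathsf K$ has spectrum within $\varepsilon$ of $g$. This is the upper bound in (2.9). ∎

**Corollary 2.7.** *In the setting of Theorem 2.6, fix $E_*$ and a real $\Theta\in C_c(\mathbb R)$ equal to one on $[0,E_*]$. For normalized $f$ in the spectral subspace of $\mathbf H_\lambda$ for $[0,E_*]$, set $\Phi[f]=\Theta(\mathsf K)c^*(\mathcal Iz^{1/2}f)\Omega$. Then $\|\Phi[f]\|\to1$ and, uniformly for bounded $\delta t$,*
$$\big\|e^{-it(H_\delta-E_0)}\Phi[f]-\Phi[e^{-i\delta t\mathbf H_\lambda}f]\big\|\to0.$$

*Proof.* Because of the gap, we may modify $F(E)=\Theta(E)^2e^{-i\delta tE}$ so that it vanishes for $E\le0$. Then (2.10) gives
$$\langle\Phi[f'],e^{-i\delta t\mathsf K}\Phi[f]\rangle=\langle f',e^{-i\delta t\mathbf H_\lambda}f\rangle+o(1).$$
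It remains to expand the squared norm. ∎

**Remark 2.8** (The renormalization is necessary). For nearest-neighbor repulsion on the honeycomb lattice, the first-order self-energy is the exchange term. It multiplies the hopping by $1+c\lambda$, with $c>0$. The operator $\mathbf H_0$ then gives the wrong limit in (2.7) already for $W=0$.

## 3. Applications

### 3.1 Interacting graphene with Kekulé-O modulation

We use the lattice conventions of [2]. The A sites form a triangular lattice through the origin. The neighbors of an A site $p$ are $p+a_j$, where $a_1=(0,1)$ and $a_2,a_3$ are its rotations by $\pm2\pi/3$. The Dirac points are $\pm K$, with $K=(4\pi/(3\sqrt3),0)$.

There are $N_f$ flavors $\sigma$, and $h_0$ is the nearest-neighbor hopping of each flavor. Let $v$ be any finite-range interaction invariant under the lattice translations and the rotation by $2\pi/3$ about the origin. This includes the Hubbard interaction and nearest-neighbor repulsion.

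Triple the cell, so that $N=6N_f$, and let $J$ be the sublattice sign. Then $\operatorname{Ran}P$ is spanned by the waves $e^{\pm iK\cdot p}$ on each sublattice and flavor, and items 1 and 2 of Assumption 2.1 hold.

For item 3, a matrix commuting with the primitive translations preserves each of the three folded momenta $0,\pm K$. At $\pm K$, the rotation acts by $1$ on the A waves and by a nontrivial cube root of unity on the B waves. An invariant matrix therefore commutes with $J$ on $\operatorname{Ran}P$, and vanishes there if it also anticommutes with $J$.

Give the bond $(p,p+a_j)$ the hopping $1+2\delta\operatorname{Re}\big(\Delta(\delta p)e^{-iK\cdot(2p+a_j)}\big)$. In Euclidean coordinates, $\mathbf H_0$ acts on each flavor as
$$\mathbf D=\begin{pmatrix}0&\mathcal A\\ \mathcal A^*&0\end{pmatrix},\qquad\mathcal A=\begin{pmatrix}\frac32(D_1+iD_2)&3\Delta\\3\bar\Delta&-\frac32(D_1-iD_2)\end{pmatrix}.$$
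Theorem 2.5 gives the spectral comparison asked for in [2], for every Lipschitz $\Delta$ and every $|\lambda|\le\lambda_0$.

### 3.2 The Kekulé vortex

Fix nonzero integers $n_1,\dots,n_q$ with zero sum, and let $n=\sum|n_j|$. Fix a smooth profile $\Delta_0\ge0$ with $\Delta_0(0)=0$ and $\Delta_0=1$ on $[1,\infty)$.

A *configuration of separation $\rho$* is a Lipschitz function $\Delta$ on a macroscopic torus containing disjoint discs $B(X_j,\rho)$, with two properties:

- in polar coordinates on the $j$th disc, $\Delta$ is a constant phase times $\Delta_0(R)e^{in_j\vartheta}$;
- outside the discs, $|\Delta|=1$ and $|\nabla\Delta|\le A/\rho$.

Let $\mathcal N$ be the number of sites per flavor, let $N_\sigma=\sum_pn_{p\sigma}$, and define the smeared excess charge
$$\mathcal Q_\sigma(f)=\sum_pf(\delta p)\big(n_{p\sigma}-\tfrac12\big).$$

**Theorem 3.1.** *There are $m,\rho_0,\lambda_1,\delta_1>0$ such that the following holds for all $\rho\ge\rho_0$, $|\lambda|\le\lambda_1$, $\delta\le\delta_1$ and $\mathbf s\in\{\pm1\}^{N_f}$. In the sector $N_\sigma=(\mathcal N+s_\sigma n)/2$, the Hamiltonian $H_\delta$ has a unique ground state $\Psi_{\mathbf s}$, with a gap of at least $\delta m/2$.*

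*Let $1\le r\le\rho$, and let $0\le f\le1$ equal one on $B(X_j,r)$ and zero on $B(X_i,r)$ for $i\ne j$. Then, in the state $\Psi_{\mathbf s}$ and for every $k$,*
$$\Big|\langle\mathcal Q_\sigma(f)\rangle-\frac{s_\sigma|n_j|}2\Big|\le C_{\delta,k}\,r^{-k},\qquad\operatorname{Var}\mathcal Q_\sigma(f)\le\frac C\delta\sum_{\text{bonds }pp'}|f(\delta p)-f(\delta p')|^2,\tag{3.1}$$
*with constants independent of $\rho$. If $f$ decreases logarithmically from one to zero between the radii $\rho^{1/2}$ and $\rho$ about $X_j$, then*
$$\big\|\big(\mathcal Q_\sigma(f)-\tfrac12s_\sigma|n_j|\big)\Psi_{\mathbf s}\big\|^2\le C_\delta/\log\rho .$$

For $N_f=1$ and $|n_j|=1$ this is the charge $\pm\frac12$ of [11]. For spin-$\frac12$ electrons, each unit vortex has charge $0$ and $S_z=\frac12$ in $\Psi_{(+,-)}$, and charge $1$ and $S_z=0$ in $\Psi_{(+,+)}$.

*Proof.* *Step 1: the Dirac operator.* On the plane, the operator $\mathbf D$ with $\Delta=\Delta_0(R)e^{in_j\vartheta}$ has a kernel of dimension $|n_j|$, by Jackiw and Rossi [12]. Since $\mathbf D^2=-\frac94\nabla^2+9|\Delta|^2+O(|\nabla\Delta|)$, it has no essential spectrum in $(-3,3)$. Choose $m<3/4$ so that none of these $q$ operators has nonzero spectrum in $(-4m,4m)$. Choose $T$ with $e^{-Tm/2}\le1/8$.

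For a small $\varepsilon$, approximate the zero modes by $n$ orthonormal functions $\phi_b\in C_c^\infty$, of which $|n_j|$ are supported near $X_j$, such that $\|\mathbf D\phi\|\le\varepsilon\|\phi\|$ on their span. On the torus, the IMS localization formula bounds $\mathbf D^2$ below by $16m^2-C/\rho$ minus an operator of rank $n$. For large $\rho$, the operator $\mathbf D$ thus has exactly $n$ eigenvalues in $(-3m,3m)$, and they lie in $[-\varepsilon,\varepsilon]$.

*Step 2: the states.* Apply Theorem 2.6 to $H_{\mathbf s}=H_\delta-\delta m\sum_\sigma s_\sigma N_\sigma$. At $\lambda=0$ its effective Hamiltonian is $\bigoplus_\sigma(\mathbf D-ms_\sigma)$. By (2.2), the interaction changes this operator by $O(\lambda)$ as a map from $H^1$ to $L^2$, uniformly in $\rho$. For small $\lambda_1$ and $\delta_1$, the Hamiltonian $H_{\mathbf s}$ therefore has a unique ground state $\Psi_{\mathbf s}$, with gap at least $\delta m/2$, for all $|\lambda|\le\lambda_1$.

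The particle numbers of $\Psi_{\mathbf s}$ are integers that depend continuously on $\lambda$, so we may compute them at $\lambda=0$. There the one-body spectrum is symmetric, and by Lemma B.3 it has exactly $n$ eigenvalues per flavor in $[-\delta m,\delta m]$. Hence $N_\sigma=(\mathcal N+s_\sigma n)/2$, which proves the first assertion.

The particle-hole map $c_p\mapsto J_pc_p^*$ preserves $H_\delta$, exchanges $\Psi_{\pm\mathbf s}$ and reverses $\mathcal Q_\sigma(f)$. The two states thus have the same energy $E$ for $H_\delta$, and opposite charges.

*Step 3: an overlap.* Let $f_b=\delta\phi_b(\delta x)$ be the lattice samples of the $\phi_b$. They are macroscopic, and $f_b=\mathcal I\phi_b+o(1)$. Let $B$ be the product, over all $b$ and $\sigma$, of $c_\sigma^*(f_b)$ if $s_\sigma=1$ and of $c_\sigma(f_b)$ if $s_\sigma=-1$. It maps the sector of $\Psi_{-\mathbf s}$ to that of $\Psi_{\mathbf s}$. On the latter sector,
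$$H_{-\mathbf s}-\inf\operatorname{spec}H_{-\mathbf s}=H_\delta-E+\delta mnN_f .$$

Consider $\langle B^*(T/\delta)B\rangle$ in the ground state of $H_{-\mathbf s}$. By Theorem 2.6 it obeys Wick's rule up to $o(1)$. Contractions within $B$ or within $B^*$ vanish by number conservation. By (2.10), the matrix of contractions between $B^*$ and $B$ is arbitrarily close to $e^{-Tm}I$ if $\varepsilon$, $\lambda_1$ and $\delta_1$ are small. Therefore
$$\big\langle B\Psi_{-\mathbf s},e^{-T(H_\delta-E)/\delta}B\Psi_{-\mathbf s}\big\rangle\ge\tfrac12 .$$
Let $\varkappa=\langle\Psi_{\mathbf s},B\Psi_{-\mathbf s}\rangle$. By the gap, the left side is at most $|\varkappa|^2+e^{-Tm/2}\|B\|^2$. Since $\|B\|\le1+o(1)$, we obtain $|\varkappa|\ge\frac12$.

*Step 4: the charge.* We use an energy filter in the manner of Hastings [9]. Let $F(E)=\int\check F(t)e^{itE}dt$ belong to $C_c^\infty(-m/2,m/2)$, with $F(0)=1$. Set
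$$\tilde B=\int\check F(t)B_t\,dt,\qquad B_t=e^{itH_\delta/\delta}Be^{-itH_\delta/\delta}.$$
The gaps in the two sectors give $\tilde B\Psi_{-\mathbf s}=\varkappa\Psi_{\mathbf s}$ and $\tilde B^*\Psi_{\mathbf s}=\bar\varkappa\Psi_{-\mathbf s}$. Writing $\mathcal Q=\mathcal Q_\sigma(f)$, we find
$$\langle\Psi_{\mathbf s},[\mathcal Q,\tilde B]\Psi_{-\mathbf s}\rangle=2\varkappa\,\langle\Psi_{\mathbf s},\mathcal Q\Psi_{\mathbf s}\rangle.\tag{3.2}$$

The fermionic Lieb–Robinson bound [15] states that $\|[n_p,e^{itH_\delta}c_{p'}e^{-itH_\delta}]\|\le Ce^{C|t|-|p-p'|}$. Apply the Leibniz rule to $[\mathcal Q,B_t]$. In the commutators with factors belonging to $X_j$, replace $\mathcal Q$ by $N_\sigma$. In the others, replace it by zero. The resulting errors involve only sites outside the discs of radius $r$ about the respective vortices. Thus
$$[\mathcal Q,B_t]=s_\sigma|n_j|B_t+\text{error},$$
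where the error is $O_\delta(e^{-cr})$ for $|t|\le cr$ and $O_\delta((1+|t|)^2)$ for all $t$. Since $\check F$ is a Schwartz function, the left side of (3.2) equals $s_\sigma|n_j|\varkappa+O_{\delta,k}(r^{-k})$. This proves the first bound in (3.1).

*Step 5: the variance.* The gap of $H_{\mathbf s}$ gives $\delta m\operatorname{Var}\mathcal Q\le\langle[\mathcal Q,[H_{\mathbf s},\mathcal Q]]\rangle$. Only the hopping contributes to the double commutator, which yields the second bound in (3.1). For the logarithmic profile, the sum over bonds is $O(1/\log\rho)$. ∎

The use of smooth sampling functions to make a fractional charge sharp is due, in one dimension, to Kivelson and Schrieffer [13].

## Appendix A. Grassmann integrals

Write $\mathbf x=(\tau,x,\alpha)$, and let $|\mathbf x-\mathbf y|$ be the $\ell^1$ distance on $(\mathbb R/\beta\mathbb Z)\times\Lambda$. All kernels are antiperiodic and invariant under time translations, and they may be measures. One-body operators are regarded as kernels supported at equal times.

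For a pseudometric $\mathfrak d$, let $\|K\|_{\mathfrak d}$ be the supremum of the total variations of the rows and columns of $e^{\mathfrak d}K$. We write $\|K\|_\kappa$ when $\mathfrak d=\kappa|\cdot|$. These norms are submultiplicative and dominate the operator norm. Let $|K|_2$ be the supremum of the $L^2$ norms of the rows and columns. Then $|BK|_2$ and $|KB|_2$ are at most $\|B\|_0|K|_2$.

A *potential* is an even series $U=\sum_m\int U_m\psi^m$ in Grassmann fields $\psi^\pm_{\mathbf x}$, with antisymmetric kernels. Let $\|U_m\|_{\mathfrak d}$ be the supremum of the densities of the one-point marginals of $e^{\operatorname{diam}_{\mathfrak d}}|U_m|$. Set $\|U\|_{\mathfrak d,r}=\sum_{m>0}r^m\|U_m\|_{\mathfrak d}$.

Let $\mathbb E_C$ be the Gaussian expectation with $\mathbb E_C\psi^-_{\mathbf x}\psi^+_{\mathbf y}=C(\mathbf x,\mathbf y)$. The covariance $C$ has *determinant bound* $\gamma$ if
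$$\big|\det\big(\langle u_i,v_j\rangle C(\mathbf x_i,\mathbf y_j)\big)_{i,j\le n}\big|\le\gamma^{2n}$$
for all $n$, all points and all unit vectors $u_i,v_j$. We use three facts.

- By Gram's inequality, $K_1YK_2$ has determinant bound $(|K_1|_2\|Y\||K_2|_2)^{1/2}$.
- For any Hermitian $h$, the kernel $(\partial_\tau+h)^{-1}$, defined at equal times by normal ordering, has determinant bound $2$ [4, 17].
- The determinant bound of a sum is at most the sum of the bounds, by Laplace expansion.

The following estimate is standard; compare [19].

**Lemma A.1.** *Suppose $C$ has determinant bound $\gamma$ and $\|C\|_{\mathfrak d}\|U\|_{\mathfrak d,r+3\gamma}\le\theta\gamma^2$, with $\theta<1$. Then $\mathbb E_Ce^{U(\cdot+\phi)}$ is a nonzero multiple of $e^{U'(\phi)}$, where $\|U'\|_{\mathfrak d,r}\le(1-\theta)^{-1}\|U\|_{\mathfrak d,r+3\gamma}$.*

*Proof.* Let $f(t)=\|U\|_{\mathfrak d,t}$. The tree formula [19] expresses the $n$th cumulant of $U(\cdot+\phi)$ as a sum over trees on $n$ vertices. Each tree line carries a covariance. Each remaining field is either replaced by $\phi$ or enters a determinant of the above type, which is averaged with a probability measure.

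The diameter of the external points is at most the sum of the vertex diameters and the line lengths. Integrating from the leaves, a tree with degrees $d_i$ contributes at most $\|C\|_{\mathfrak d}^{n-1}\prod_if^{(d_i)}(r+\gamma)$. For $n\ge2$ there are $(n-2)!/\prod(d_i-1)!$ such trees.

Summing over the degrees gives $(n-2)!\,\|C\|_{\mathfrak d}^{n-1}$ times the coefficient of $t^{n-2}$ in $f'(r+\gamma+t)^n$. That coefficient is at most
$$\gamma^{2-n}f'(r+2\gamma)^n\le\gamma^{2-2n}f(r+3\gamma)^n.$$
Divide by $n!$ and sum over $n$. ∎

Consider $\mathsf H=d\Gamma(h)+\lambda V$, with $h$ and $\lambda$ possibly complex. Let $\mathcal V$ be the normal-ordered symbol of $-\lambda V$, integrated over time. Suppose that $\Sigma$ and $G=(\partial_\tau+h+\Sigma)^{-1}$ have finite norms $\|\cdot\|_0$. Then the unnormalized generating function of the Schwinger functions, with sources $\mathfrak s^\pm$, is a nonzero multiple of
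$$e^{(\mathfrak s^+,G\mathfrak s^-)}\,\mathbb E_G\,e^{\mathcal V_\Sigma(\cdot+G\mathfrak s)},\qquad\mathcal V_\Sigma=\mathcal V+(\psi^+,\Sigma\psi^-),\quad G\mathfrak s=(G\mathfrak s^-,\mathfrak s^+G).\tag{A.1}$$

Indeed, when $G=g:=(\partial_\tau+h_1)^{-1}$ with $h_1$ Hermitian, this is the Dyson series combined with Wick's rule. In general, put $B=G^{-1}-g^{-1}$. Then $G-g=-g(B-BGB)g$, so $G$ has a finite determinant bound, and all series converge absolutely at finite $\beta$ and $L$. By integration by parts, $F\mapsto\mathbb E_g[e^{-(\psi^+,B\psi^-)}F]$ obeys Wick's rule with covariance $G$. It is thus a multiple of $\mathbb E_G$, and $F=e^{(\psi^+,B\psi^-)}$ shows that the multiple is nonzero.

We say that $\mathsf H$ has *data* $(\Sigma,U)$ if $U$ has only degrees $m\ge4$ and the generating function is a nonzero multiple of $\exp\big((\mathfrak s^+,G\mathfrak s^-)+U(G\mathfrak s)\big)$. Then $G$ is the two-point function, $\Sigma$ is the self-energy, and $U(G\mathfrak s)$ generates the higher connected functions.

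**Lemma A.2.** *Suppose $\mathsf H$ has data $(\Sigma,U)$. Let $K$ be a one-body operator for which $\tilde G=(G^{-1}+K)^{-1}$ exists. Assume that $\tilde G-G$ has determinant bound $10^{-3}r$ and that*
$$(\|G\|_{\mathfrak d}+\|\tilde G\|_{\mathfrak d})\|U\|_{\mathfrak d,r}\le10^{-10}r^2.$$
*Then $\mathsf H+d\Gamma(K)$ has data $(\Sigma',U')$, with two-point function $G'=\tilde G+\tilde G\sigma\tilde G$, where*
$$\|\sigma\|_{\mathfrak d},\ \|\Sigma'-\Sigma\|_{\mathfrak d}\le4r^{-2}\|U\|_{\mathfrak d,r},\qquad\|U'\|_{\mathfrak d,r'}\le1.02\,(r'/r)^4\|U\|_{\mathfrak d,r}\quad(r'\le0.99r).$$

*Proof.* By (A.1), $\mathbb E_Ge^{\mathcal V_\Sigma(\cdot+\phi)}$ is a nonzero multiple of $e^{U(\phi)}$. Apply (A.1) to the new Hamiltonian with the same $\Sigma$, and use $\mathbb E_{\tilde G}=\mathbb E_{\tilde G-G}\mathbb E_G$. By Lemma A.1,
$$\mathbb E_{\tilde G-G}\,e^{U(\cdot+\phi)}=\text{const}\cdot\exp\big((\phi^+,\sigma\phi^-)+\tilde U(\phi)\big),$$
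where $\tilde U$ has degrees at least four. The exponent has norm at most $1.001\|U\|_{\mathfrak d,r}$ at radius $0.997r$.

The logarithm of the new generating function is $(\mathfrak s^+,G'\mathfrak s^-)+\tilde U(\tilde G\mathfrak s)$, up to a constant. Hence
$$\Sigma'=\Sigma-(1+\sigma\tilde G)^{-1}\sigma,\qquad U'(\phi)=\tilde U\big((1+\tilde G\sigma)^{-1}\phi^-,\ \phi^+(1+\sigma\tilde G)^{-1}\big).$$
The bounds follow from $\|\sigma\|_{\mathfrak d}\|\tilde G\|_{\mathfrak d}\le10^{-9}$ and the absence of degrees below four in $\tilde U$. ∎

## Appendix B. Estimates on one-body operators

Let $k=(k_0,\xi)$ with $\operatorname{Re}\xi\in[-\pi,\pi]^d$, and let $\langle k\rangle=\mu+|\operatorname{Re}k|$. The symbol of a translation invariant kernel on the torus is $\hat\sigma(k)=\int\sigma(0,d\mathbf y)e^{ik\cdot\mathbf y}$, where the integral is over the centered fundamental domain. It is thus defined for all complex $k$.

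**Lemma B.1.** *There are $c_0,\theta_0>0$ with the following property. Let $0<\mu\le1$, $\kappa=c_0\mu$, $\min(\beta,L)\ge1/\mu$ and $R\in\{R_\mu,-R_\mu,R_{\mu/2}\}$. Let $\hat\Sigma$ be analytic for $|\operatorname{Im}k_i|\le3\kappa/2$, periodic in $\xi$, and such that*
$$|\hat\Sigma(k)-S|\le\theta_0\langle k\rangle,\qquad S=QSQ,\qquad|S|\le\theta_0 .$$
*Then $G=(\partial_\tau+h_0+R+\Sigma)^{-1}$ satisfies, with constants independent of $\mu,\beta,L,\Sigma$,*
$$|\hat G(k)|\lesssim\langle k\rangle^{-1},\qquad\|\chi_\mu G\|_\kappa\lesssim\mu^{-1},\qquad|\chi_\mu G|_2^2\lesssim\mu^{d-1}.$$

*Proof.* Write $\hat R=m(\xi)J$ and $\hat g=(ik_0+a+mJ)^{-1}$. For real $\xi$ we have $(a+mJ)^2=a^2+m^2\gtrsim(\mu+|\xi|)^2$. Hence $|\hat g|\lesssim\langle k\rangle^{-1}$ for real $k$. Since $|\nabla m|\lesssim1$ in the strip, this bound persists there for small $c_0$.

Next, $a(0)\hat g=1-(ik_0+a-a(0)+mJ)\hat g$ is bounded, and so is $Q\hat g$. Thus $|\hat\Sigma\hat g|\lesssim\theta_0$, and a Neumann series gives the first estimate.

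In the strip, $|\hat\chi_\mu|\lesssim e^{-c|\xi|^2/\mu^2}$. So $\int|\hat\chi_\mu\hat G|^2\lesssim\mu^{d-1}$ on every horizontal slice, and the same holds for the Riemann sum over the torus frequencies. The latter bound is the third estimate. The former, by Plancherel's theorem, bounds $e^{3\kappa|\mathbf x|/2}\chi_\mu G$ in $L^2(\mathbb R\times\mathbb Z^d)$ by $C\mu^{(d-1)/2}$. The Cauchy–Schwarz inequality and periodization give the second estimate. ∎

**Lemma B.2** (Combes–Thomas estimate). *Let $h$ be Hermitian, without spectrum in $(-\gamma,\gamma)$, and let $0\le\gamma'<\gamma$. Suppose $\|e^\varphi he^{-\varphi}-h\|\le(\gamma-\gamma')/4$ for all $\kappa$-Lipschitz functions $\varphi$ on $\Lambda$. Then $G=(\partial_\tau+h)^{-1}$ satisfies*
$$|G(\mathbf x,\mathbf y)|\le2e^{-\gamma'|\tau-\tau'|-\kappa|x-y|}.$$
*If $\kappa\le\mu$ and $\mu L\ge1$, the kernel $\chi_\mu G\chi_\mu$ satisfies the same bound with the constant $C\mu^d$.*

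*Proof.* The spectral theorem gives $\|G(\tau)\|\le e^{-\gamma|\tau|}$, where $|\tau|$ is the distance on the circle. So $\int e^{\gamma'|\tau|}\|G(\tau)\|d\tau\le2/(\gamma-\gamma')$. A Neumann series yields $\|e^\varphi G(\tau)e^{-\varphi}\|\le2e^{-\gamma'|\tau|}$. Take $\varphi=\kappa|\cdot-y|$. For the last claim, use $\sum_xe^{2\kappa|x|}\chi_\mu(x)^2\lesssim\mu^d$. ∎

For all our one-body operators, including $R_\mu$, the conjugation error is $O(\kappa)$ when $\kappa\le\mu$. After decreasing $c_0$, the free propagator $g_\mu=(\partial_\tau+h_0+R_\mu)^{-1}$ therefore satisfies
$$|g_\mu(\mathbf x,\mathbf y)|\le2e^{-4c_0\mu|\mathbf x-\mathbf y|},\tag{B.1}$$
on the torus as well as in infinite volume.

**Lemma B.3.** *For small $\lambda_0$ and each $F\in C_0(\mathbb R)$,*
$$\big\|Z^{-1/2}F(\mathsf h)Z^{-1/2}-\mathcal Iz^{-1/2}F(\mathbf H_\lambda)z^{-1/2}\mathcal I^*\big\|\to0$$
*as $\delta\to0$, uniformly in $\lambda$, $\ell$ and $W$ for given $A$. The spectra of $\mathsf h$ and $\mathbf H_\lambda$ approach each other locally, and the ranks of isolated spectral clusters agree. For fixed $\ell$ and $T>0$, $\operatorname{Tr}e^{-T|\mathsf h|}$ is bounded.*

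*Proof.* Let $b(\xi)=P\,\xi\cdot\nabla a_\lambda(0)P$. For small $k$, the Schur complement of $ik_0Z+a_\lambda(\xi)$ on $\operatorname{Ran}P$ is $ik_0z+b(\xi)+O(|k|^2)$, and the off-diagonal blocks are $O(|k|)$. Hence
$$(ik_0Z+a_\lambda(\xi))^{-1}=(ik_0z+b(\xi))^{-1}P+O(1).\tag{B.2}$$
For the other values of $\xi$, both inverses are bounded.

Fix a large $y$ and put $\varrho_0=(iyz+b(D_X))^{-1}$. Let $\mathcal W=\delta^{-1}(h^{\rm ren}-a_\lambda(D_x))$ and $\mathsf m=P(\sum_uw_u+\mathcal Zw)P$. Then (B.2) reads
$$\delta\,(i\delta yZ+a_\lambda(D_x))^{-1}=\mathcal I\varrho_0\mathcal I^*+O(\delta).$$

Moreover, $\|(\mathcal I^*\mathcal W\mathcal I-\mathsf m)f\|\lesssim\delta\|f\|_{H^1}$. To see this, mollify $f$ and $w$ to frequencies below $1/\delta$, at a cost $O(\delta)$. Sampling then respects their product, and the shifts by $\delta u$ cost another $O(\delta)$.

As $\varrho_0$ maps $L^2$ into $H^1$, Neumann series in $\mathcal W$ and $\mathsf m$ give
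$$(iy+\mathsf h)^{-1}=\mathcal J(iy+\mathbf H_\lambda)^{-1}\mathcal J^*+O(\delta),\qquad\mathcal J=Z^{1/2}\mathcal Iz^{-1/2}.$$
Here $\mathcal J$ is a partial isometry, and $(1-\mathcal J^*\mathcal J)(iy+\mathbf H_\lambda)^{-1}=O(\delta)$. The claims on $F$ and on the spectra follow by the Stone–Weierstrass theorem.

Finally, the eigenvalues of $\mathsf h$ differ by $O(1)$ from those with $\mathcal W=0$. The latter have modulus at least $c|\xi|/\delta$ at momentum $\xi$, which bounds the trace. ∎

## Appendix C. Proof of Proposition 2.3

### C.1 Lowering the regulator

Set $\mu_j=2^{-j}$, $\kappa_j=c_0\mu_j$ and $r_j=A_0\mu_j^{15/16}$. In this subsection $W$ is any complex one-body operator of range at most $r_*$, and $|W|:=\|W\|_{2\kappa_0}$. A superscript $0$ indicates $W=0$.

**Proposition C.1.** *There are positive constants $c_1,A_0,C_1,\dots,C_4,\lambda_0$ with the following property. Let $\min(\beta,L)\ge1/\mu_j$, let $\lambda\in\mathbb C$ with $|\lambda|\le2\lambda_0$, and let $|W|\le c_1\mu_j$. Then $d\Gamma(h_0+W+R_{\mu_j})+\lambda V$ has data $(\Sigma_j,U_j)$, analytic in $(\lambda,W)$. With $\sigma_j=\Sigma_j-\Sigma_{j-1}$ and $\Sigma_{-1}=0$,*
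$$\|G_j^0\|_{\kappa_j}\le C_1\mu_j^{-1},\qquad\|U_j\|_{\kappa_j,r_j}\le C_2|\lambda|\mu_j^{29/8},\qquad\|\sigma_j\|_{2\kappa_j}\le C_3|\lambda|\mu_j^{7/4},\tag{C.1}$$
$$\big|\hat\Sigma_j^0(0)-Q\hat\Sigma_j^0(0)Q\big|\le C_4|\lambda|\mu_j^{7/4}.\tag{C.2}$$

*Proof.* The constants are chosen in the order $C_1,c_1,A_0,C_2,C_3,C_4,\lambda_0$.

*The initial scale.* Let $\tilde G=(g_1^{-1}+W)^{-1}$. By (B.1) and a Neumann series, $\|\tilde G\|_{2\kappa_0}\lesssim1$ for small $c_1$. The kernel $\tilde G$ is $g_1$ plus a kernel of Gram type, so its determinant bound is $O(1)$. Apply Lemma A.1 to $(\tilde G,\mathcal V)$ and separate the quadratic part as in Lemma A.2. This gives (C.1) for $j=0$.

Now assume (C.1) up to $j$, and (C.2) up to $j-1$. Write $\mu=\mu_j$ and $\chi=\chi_\mu$.

*Step 1: the unmodulated propagator.* The bound (C.2) holds at $j$ with the provisional constant $4C_4+CC_3$. In the strip of Lemma B.1, we also have
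$$|\nabla\hat\Sigma_j^0|\lesssim C_3|\lambda|\sum_{i\le j}\mu_i^{3/4}.$$
So Lemma B.1 applies to $\Sigma_j^0$ if $\lambda_0$ is small.

Let $K=R_{\mu/2}-R_\mu$ or $K=-2R_\mu$. Since $\chi_{\mu/2}=\chi^4$, in both cases $K=\chi K'\chi$ with $\|K'\|_{\kappa_j}\lesssim\mu$. By Lemma B.1, the inverse $\tilde G^0=((G_j^0)^{-1}+K)^{-1}$ exists, and
$$\tilde G^0-G_j^0=-(\tilde G^0\chi)K'(\chi G_j^0),\qquad\|\tilde G^0-G_j^0\|_{\kappa_j}\le C_*/\mu.$$
The constant $C_*$ comes from Lemma B.1 alone. Taking $C_1\ge2C_*$, we get $\|\tilde G^0\|_{\kappa_j}\le\frac32C_1/\mu$.

*Step 2: the modulation.* Let $\mathsf E=W+\Sigma_j-\Sigma_j^0$. Each $\sigma_i$ is analytic on the ball $|W|\le c_1\mu_i$. The Schwarz lemma therefore gives
$$\|\mathsf E\|_{\kappa_j}\le|W|\Big(1+2C_3|\lambda|c_1^{-1}\sum_{i\le j}\mu_i^{3/4}\Big)\le2|W|.\tag{C.3}$$
If $c_1\le1/(6C_1)$, the Neumann series for $G_j=(1+G_j^0\mathsf E)^{-1}G_j^0$ and $\tilde G=(1+\tilde G^0\mathsf E)^{-1}\tilde G^0$ converge with ratio at most $\frac12$. Together with Lemma B.1, they give
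$$\|G_j\|_{\kappa_j}+\|\tilde G\|_{\kappa_j}\lesssim\mu^{-1},\qquad|\chi G_j|_2^2+|G_j\chi|_2^2+|\tilde G\chi|_2^2\lesssim\mu^{d-1}.\tag{C.4}$$

Thus $\tilde G-G_j=-(\tilde G\chi)K'(\chi G_j)$ has determinant bound $C\mu^{d/2}$. Since $d\ge2$, this is at most $10^{-3}r_j$ for large $A_0$. Furthermore, $\mu^{-1}\|U_j\|_{\kappa_j,r_j}/r_j^2\lesssim|\lambda|\mu^{3/4}$. So Lemma A.2 applies to both choices of $K$. In each case the self-energy changes by at most $4C_2A_0^{-2}|\lambda|\mu^{7/4}$ in $\|\cdot\|_{\kappa_j}$.

*Step 3: the relevant term.* Take $W=0$. Let $S^\pm$ be the average of the self-energy symbol over $k=(\pi/\beta,0)$ and $(-\pi/\beta,0)$, for the regulator $\pm R_\mu$. Taylor's formula and Step 2 with $K=-2R_\mu$ give
$$|S^+-\hat\Sigma_j^0(0)|\lesssim C_3|\lambda|\beta^{-2}\mu^{-1/4}\le C_3|\lambda|\mu^{7/4},\qquad|S^+-S^-|\lesssim C_2|\lambda|\mu^{7/4}.$$

The Hamiltonians are symmetric matrices in the occupation basis, so their two-point functions satisfy $G^\pm(\tau)^T=G^\pm(\tau)$. The map $c_p\mapsto J_pc_p^*$ preserves $d\Gamma(h_0)$ and $V$, and reverses the regulator. Hence $G^-(\tau)=-JG^+(-\tau)J$, and so $S^-=-JS^+J$.

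The part of $S^+$ that commutes with $J$ is therefore $\frac12(S^+-S^-)$, which is small by the second bound above. The part that anticommutes with $J$ commutes with $\mathcal U$, and has the form $QSQ$ by Assumption 2.1. This proves (C.2) at $j$, with $C_4$ independent of the provisional constant.

*Step 4: the next scale.* Take $K=R_{\mu/2}-R_\mu$ in Step 2. The bound on $\sigma_{j+1}$ follows from $2\kappa_{j+1}=\kappa_j$. The bound on $U_{j+1}$ follows from $1.02\cdot2^{-15/4}<2^{-29/8}$. Finally,
$$\|G_{j+1}^0\|_{\kappa_j}\le(1+10^{-9})\tfrac32C_1/\mu\le C_1/\mu_{j+1}.$$
All quantities are given by uniformly convergent series, and so are analytic. ∎

### C.2 The renormalized coefficients

Let $\mathcal L_j$ and $\mathcal L^{(j)}$ be the derivatives of $\Sigma_j$ and $\sigma_j$ with respect to $W$ at $W=0$. By Cauchy's estimates,
$$\|\mathcal L^{(i)}W\|_{2\kappa_i}\lesssim|\lambda|\mu_i^{3/4}|W|,\qquad\|\sigma_i-\sigma_i^0-\mathcal L^{(i)}W\|_{2\kappa_i}\lesssim\mu_i^{-1/4}|W|^2.\tag{C.5}$$
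We identify a constant family $e=(e_u)$ with the operator having these hoppings. The *local coefficients* at scale $j$ are $\hat\Sigma_j^0(0)$, $\nabla_k\hat\Sigma_j^0(0)$ and $\widehat{\mathcal L_je}(0)$.

**Lemma C.2.** *Let $|\lambda|\le\lambda_0$. For fixed $j$, the local coefficients converge as $\beta,L\to\infty$. Suppose that $\mu_j\ge\delta$ and $\mu_j\min(\beta,L)\gtrsim\delta^{-\eta}$.*

1. *The local coefficients differ from their limits by $O(\delta^\infty)$.*
2. *Let $i\le j$. If $|W|\le1$ and $W$ vanishes within distance $\delta^{-\eta}/\mu_i$ of $x_0$, then the rows and columns of $\mathcal L^{(i)}W$ at $x_0$ have total variation $O(\delta^\infty)$.*

*Proof.* The coefficient of $\lambda^n$ in $\Sigma_j^0$ or $\mathcal L_jW$ is a sum of at most $(Cn)^{Cn}$ connected Feynman graphs. Each has at most $2n+1$ lines $g_{\mu_j}$, and for $\mathcal L_jW$ one insertion of $W$. Use half of the decay in (B.1) to integrate over the vertices. Configurations in which the lines have total length at least $D/\mu_j-Cn$ then contribute at most $(Cn/\mu_j)^{Cn}e^{-cD}$.

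On the torus, each line is the periodization of the infinite-volume propagator. Unfold the integral along a spanning tree. It differs from the infinite-volume integral only through configurations in which a loop winds or an external point leaves the fundamental domain. These have $D=\frac12\mu_j\min(\beta,L)$. The Taylor coefficients therefore converge, and Vitali's theorem gives the limits.

In item 2, every graph of $\mathcal L_iW$ or $\mathcal L_{i-1}W$ joins $x_0$ to the support of $W$. So we may take $D=\delta^{-\eta}$.

In both cases the quantity to be estimated is analytic and bounded on $|\lambda|\le2\lambda_0$. Use the graph bound for $n\le D^{1/2}$ and Cauchy's bound for $n>D^{1/2}$. Since $D\gtrsim\delta^{-\eta}$ and $\mu_j\ge\delta$, both sums are $O(\delta^\infty)$. ∎

By (C.1) and (C.5), the increments of the three local coefficients are $O(|\lambda|\mu_j^{7/4})$, $O(|\lambda|\mu_j^{3/4})$ and $O(|\lambda|\mu_j^{3/4})$. Taking first $\beta,L\to\infty$ and then $j\to\infty$, we define
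$$S_0=\lim\hat\Sigma_j^0(0),\quad i(Z-I)=\lim\partial_{k_0}\hat\Sigma_j^0(0),\quad S_i=\lim\partial_{\xi_i}\hat\Sigma_j^0(0),\quad\mathcal Ze=\lim\widehat{\mathcal L_je}(0).$$
Property (2.2) follows from these bounds and (C.2). Hermiticity follows from $\hat G(k_0)^*=\hat G(-k_0)$, which holds for real $\lambda$ and Hermitian $W$. We decrease $\lambda_0$ so that Lemma B.1 applies to the symbol
$$\hat\Sigma^{\rm ren}(k)=ik_0(Z-I)+S_0+\sum_iS_i\sin\xi_i .$$

### C.3 Comparison at the last scale

From now on $\lambda$ is real, $W$ satisfies Assumption 2.2, and $\mu=\mu_j$ is given by (2.5). For small $\delta$ we have $|W|\le c_1\mu$. Write $\chi=\chi_\mu$, $G=G_j$ for the two-point function of Proposition C.1, and $\mathcal G=\mathcal G_1$.

In regime (T) let $\mathfrak d=0$. In regime (G) let $\mathfrak d=\delta g'|\tau-\tau'|+c\varepsilon\delta|x-y|$, with $c$ small. In both cases $\mathfrak d\lesssim\delta|\cdot|$, which is much smaller than $\kappa_j|\cdot|$.

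**Lemma C.3.** *We have $\|G-\mathcal G\|\lesssim\mu^{-1/4}$ and $\|\chi(G-\mathcal G)\chi\|_{\mathfrak d}\lesssim\mu^{-2/3}$.*

*Proof.* Expand $w(X)=\sum_ew_e(X)e$ in a basis of constant families. Then $G^{-1}-\mathcal G^{-1}=F_1+F_2+F_3$, where
$$F_1=\Sigma_j^0-\Sigma^{\rm ren},\quad F_2=\delta\sum_ew_e(\delta x)(\mathcal L_je-\mathcal Ze),\quad F_3=\Sigma_j-\Sigma_j^0-\delta\sum_ew_e(\delta x)\mathcal L_je.$$

For real $k$, the first-order Taylor remainders of the $\hat\sigma_i^0$ add up to at most
$$C\sum_i\mu_i^{7/4}\min(|k|/\mu_i,|k|^2/\mu_i^2)\lesssim|k|^{7/4}.$$
With Lemma C.2 and the rates of convergence of the local coefficients, this gives $|\hat F_1|\lesssim\langle k\rangle^{7/4}$. In the same way, the symbol of $\mathcal L_je-\mathcal Ze$ is $O(\langle k\rangle^{3/4})$.

We next show that $\|F_3\|_0\lesssim\delta^{2-\eta}\mu^{-1/4}$. By (C.5), the terms nonlinear in $W$ contribute $O(\delta^2\mu^{-1/4})$. For the linear terms, fix $x_0$ and $i$. Split $W-\delta w(\delta x_0)$ into its parts within and beyond the distance $\delta^{-\eta}/\mu_i$ from $x_0$. The near part has norm $O(\delta^{2-\eta}/\mu_i)$, and the far part is negligible by Lemma C.2.

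Hence the rows and columns of $\mathcal L^{(i)}(W-\delta w(\delta x_0))$ at $x_0$ have total variation $O(\delta^{2-\eta}\mu_i^{-1/4})$. For the columns, we must also move the argument of $w_e$ from one end of the kernel $\mathcal L^{(i)}e$ to the other. By (C.5) this costs $O(\delta^2\mu_i^{-1/4})$. Summing over $i\le j$ proves the claim.

By Lemma B.1 and Neumann series in the modulation, the operators $\langle k\rangle G$ and $\mathcal G\langle k\rangle$ are bounded. Therefore
$$\|G-\mathcal G\|=\|\mathcal G(F_1+F_2+F_3)G\|\lesssim\mu^{-1/4}\big(1+\delta/\mu+\delta^{2-\eta}/\mu^2\big)\lesssim\mu^{-1/4}.$$

Both $\hat G(k_0)$ and $\hat{\mathcal G}(k_0)$ are $O(1/|k_0|)$. Plancherel's theorem in time gives
$$|\chi(G-\mathcal G)\chi|_2^2\lesssim\mu^d\beta^{-1}\sum_{k_0}\min(\mu^{-1/4},|k_0|^{-1})^2\lesssim\mu^{d-1/4}.$$
On $|\mathbf x-\mathbf y|\le\mu^{-1}\log^2\delta$ the weight $e^{\mathfrak d}$ is bounded. By the Cauchy–Schwarz inequality, this region contributes $O(\mu^{-5/8}|\log\delta|^{d+1})$ to the norm. Outside it, both kernels decay at a rate proportional to $\mu$, by (C.4) and Lemma B.2, and they contribute $O(\delta^\infty)$. ∎

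### C.4 Removing the regulator

Put $\mathsf M=M^{d+1}\lesssim\delta^{-1/100}$. In both regimes,
$$\|\mathcal G_s\|\lesssim\delta^{-1},\qquad\|\chi\mathcal G_s\chi\|_{\mathfrak d}\lesssim M^d\delta^{-1}.\tag{C.6}$$
In regime (T), this follows from $|k_0|\ge\pi/\beta$ and the pointwise bound $|\chi\mathcal G_s\chi|\lesssim\mu^d$, integrated over the volume $\beta L^d$. In regime (G), Lemma B.3 shows that $\mathsf h$ has a gap of at least $g'+3\varepsilon/4$, and we apply Lemma B.2 with $\gamma'=\delta(g'+\varepsilon/2)$.

Let $K=-(1-s)R_\mu=\chi K'\chi$, where $K'=-(1-s)\mu J$. The resolvent identity gives
$$(1+\chi\mathcal G\chi K')^{-1}=1-\chi\mathcal G_s\chi K',$$
and by (C.6) this has norm $O(\mathsf M)$ in $\|\cdot\|_{\mathfrak d}$. By Lemma C.3, replacing $\mathcal G$ by $G$ is a perturbation of size $O(\mu^{1/3})\ll1/\mathsf M$. Hence $Y=K'(1+\chi G\chi K')^{-1}$ exists, $\|Y\|_{\mathfrak d}\lesssim\mu\mathsf M$, and
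$$\tilde G=(G^{-1}+K)^{-1}=G-G\chi Y\chi G.\tag{C.7}$$

By (C.4), $\|\tilde G\|_{\mathfrak d}\lesssim\mathsf M/\mu$, and $\tilde G-G$ has determinant bound $C(\mu^d\mathsf M)^{1/2}\ll r_j$. Also $\mathsf M\mu^{-1}\|U_j\|_{\mathfrak d,r_j}/r_j^2\lesssim\mathsf M\mu^{3/4}\ll1$. So Lemma A.2 applies. It shows that $H_{\delta,s}$ has data $(\Sigma,U)$, with
$$G_s=\tilde G+\tilde G\sigma\tilde G,\quad\|\sigma\|_{\mathfrak d}\lesssim\mu^{7/4},\quad\|G_s\|_{\mathfrak d}\lesssim\mathsf M/\mu,\quad\|U_m\|_{\mathfrak d}\le C_m\mu^{29/8-15m/16}.\tag{C.8}$$
From here on, $G_s$ again denotes the two-point function of $H_{\delta,s}$.

*Proof of item 1.* We have $\tilde G-\mathcal G_s=(1-\tilde GK)(G-\mathcal G)(1-K\mathcal G_s)$. By Lemma C.3, (C.6) and (C.8),
$$\|G_s-\mathcal G_s\|\lesssim\mathsf M^2\mu^{-1/4}\lesssim\delta^{-0.27}.$$

*Proof of item 2.* Let $f$ be macroscopic, placed at a fixed time, and let $u=G_sf$. Plancherel's theorem gives
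$$\|u\|_{L^2}^2\lesssim\beta^{-1}\sum_{k_0}\min(\mathsf M/\mu,|k_0|^{-1})^2\lesssim\delta^{-1.01}.$$

For a pointwise bound, let $G^0=G^0_j$ be the unmodulated propagator of Proposition C.1. The resolvent identity gives $|\hat G^0-\hat g_1|\lesssim(1+|k_0|)^{-1}(\mu+|k_0|)^{-1}$. So $G^0$, as a function of time and spatial momentum, is $O(|\log\delta|)$. Consequently $\sup|G^0f|\lesssim\delta^{d/2}|\log\delta|$.

By (C.3), (C.7) and (C.8), we have $G_s=BG^0$ with $\|B\|_0\lesssim\mathsf M$. Hence $\sup|u|\lesssim\delta^{0.98}$. The same bounds hold for the transposed kernel.

The connected function is $m!\int U_m\,u_1\cdots u_m$. Estimate two factors in $L^2$ and the others in $L^\infty$. For $m\ge4$, the result is at most
$$C_m\,\delta^{29/8-15m/16}\,\delta^{-1.01}\,\delta^{0.98(m-2)}\le C_m\delta^{1/2}.$$

*Proof of item 3.* Write $G_s=g_1-g_1B'G_s$, where $B'=G_s^{-1}-g_1^{-1}$ satisfies $\|B'\|_{\mathfrak d}\lesssim1$. By (B.1) and (C.8), $|G_s|\le\delta^{-C}e^{-\mathfrak d}$ pointwise. Attaching these propagators to $U_m$ shows that every connected $m$-point function is bounded by $C_m\delta^{-C_m}e^{-\operatorname{diam}_{\mathfrak d}}$.

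Products at equal times are limits of time-ordered products. The truncated expectation of two monomials is a sum of products of connected functions, and in each product at least one factor contains both times. This proves (2.6) in regime (G).

For $H_{\delta,1}$, the same argument applies directly to the data of Proposition C.1, with $\mathfrak d=\kappa_j|\cdot|$, for every $\beta\ge1/\mu$. This completes the proof of Proposition 2.3. ∎
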